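\documentclass{article}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\def\Gm{\mathbf G_m}
\def\logGm{\mathbf G_{\log}}
\def\GL{\mathrm{GL}}
\def\logGL{\mathbf{GL}_{n,\log}}
\def\Spec{\operatorname{Spec}}
\def\Frac{\operatorname{Frac}}
\def\CH{\operatorname{CH}}
\def\tr{\operatorname{tr}}
\def\Fr{\operatorname{Fr}}
\def\A{\mathbf A}
\def\bP{\mathbf P}
\def\E{\mathbf E}
\def\M{\mathbf M}
\def\cO{\mathcal O}
\def\m{\mathfrak m}

\begin{document}

\title{Logarithmic \'etale descent for vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every vector bundle on the interior of a henselian, logarithmically regular local scheme of characteristic zero is trivial. In particular, finitely generated projective modules over $\kappa[[P]][P^{-1}]$ are free for every toric monoid $P$ and every field $\kappa$ of characteristic zero. We deduce that logarithmic vector bundles of every rank form a stack in the full logarithmic \'etale topology on logarithmically regular schemes of characteristic zero. The same results hold in characteristic $p$ when the logarithmic structure has rank at most $p$.
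\end{abstract}

\setcounter{secnumdepth}{5}
\renewcommand{\theparagraph}{\thesection.\arabic{paragraph}}

\section{Introduction}

A logarithmic modification creates new line bundles, so $\Gm$-torsors do not satisfy descent in the full logarithmic \'etale topology. The remedy in logarithmic geometry is to enlarge $\Gm$ to the group $\logGm$ of sections of $M^{\rm gp}$. Torsors under $\logGm$ are the objects of the logarithmic Picard group \cite{logpic}, and their descent is the subject of the note \cite{MW} by Molcho and Wise. Suppose that $X$ is logarithmically regular and that $j : X^\circ \to X$ is its \emph{interior}, the open subset where the logarithmic structure is trivial. Then $M_X^{\rm gp} = j_\ast \Gm$ \cite[Theorem~(11.6)]{Kato94}, and descent comes down to the fact that line bundles on $X^\circ$ are trivial locally on $X$.

This paper proves the corresponding statement in every rank. For a logarithmically regular $X$, put
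\begin{equation*}
\logGL(X) = \GL_n\bigl(\Gamma(X^\circ, \cO_X)\bigr).
\end{equation*}
A \emph{logarithmic vector bundle} of rank $n$ is a torsor under $\logGL$ in the strict \'etale topology. For $n = 1$ this is a logarithmic line bundle.

\paragraph{Theorem} \label{thm:descent}
On logarithmically regular logarithmic schemes of characteristic zero, logarithmic vector bundles of rank $n$ form a stack in the full logarithmic \'etale topology, and they are equivalent to vector bundles of rank $n$ on the interior. The same is true on logarithmically regular logarithmic schemes of characteristic $p > 0$ whose characteristic monoids have rank at most $p$.

\paragraph{}
In rank one the proof is a calculation of the class group of a toric singularity. In higher rank one needs a Quillen--Suslin theorem for toric singularities, and this is our main result.

\paragraph{Theorem} \label{thm:main}
Let $R$ be a henselian, logarithmically regular local ring that contains a field of characteristic $p \geq 0$. Let $r$ be the rank of its characteristic monoid, and let $\mathcal E$ be a vector bundle on the interior of $\Spec R$.
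\begin{enumerate}[label=(\roman{*})]
\item If $p = 0$ or $p \geq r$ then $\mathcal E$ is trivial.
\item For any $p > 0$, the pullback of $\mathcal E$ by some power of Frobenius is trivial.
\end{enumerate}

\paragraph{}
For example, if $\kappa$ is a field of characteristic zero and $P$ is any sharp, fine, and saturated monoid, then every finitely generated projective module over $\kappa[[P]][P^{-1}]$ is free. With polynomials in place of power series this is Swan's theorem on Laurent polynomial rings \cite{Swan}, and its counterpart for $\kappa[P]$ itself is Gubeladze's theorem \cite{Gubeladze}.

The local problem goes back to Quillen, who asked whether projective modules over $R[1/f]$ are free when $f$ is a regular parameter of a regular local ring $R$ \cite{Quillen}. In equal characteristic this was settled by Bhatwadekar and Rao \cite{BR} together with Popescu's theorem; see \cite{Ces24} for other structure groups. Rao, following Nori, extended the question to several parameters, which is the case $P = \mathbf N^r$. He and Keshari--Lokhande obtained results under bounds on the rank or the dimension \cite{Rao, KL}, and \cite[2.2.3]{Ces22} has a survey.

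All of that work concerns regular $R$. In that case homotopy purity allows the boundary divisors to be removed one at a time (compare \cite[Corollary~4.9]{Hurewicz}), and what is new here is the singular case. This case is exactly what descent requires. Indeed, granting the regular case, a bundle on $X^\circ$ defines a logarithmic vector bundle on a toric resolution of $X$, and the latter descends if and only if the bundle is trivial locally on $X$.

\paragraph{}
The usual methods move the locus where a bundle is not trivial by a general projection or by a contracting homotopy. At a toric singularity there is no smooth projection, and the contracting torus action does not preserve an \'etale neighborhood of the vertex. We show that the contraction nevertheless exists in cohomology with finite coefficients. This gives a Gersten injectivity theorem for all motivic cohomology theories:

\paragraph{Theorem} \label{thm:gersten}
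Let $X$ be the spectrum of a henselian, logarithmically regular local ring $R$ that contains a prime field $k$. Let $N$ be a positive integer that is invertible in $k$, and let $\E$ be a motivic spectrum over $k$ that is annihilated by $N_\epsilon = \sum_{i=0}^{N-1} \langle (-1)^i \rangle$. Then $\E^{\ast,\ast}(X^\circ) \to \E^{\ast,\ast}(\Frac R)$ is injective.

\paragraph{}
Finite coefficients are enough for Theorem~\ref{thm:main}. Bundles on $X^\circ$ are stably free, so it suffices to complete unimodular rows. By Suslin's $n!$ theorem, a row can be completed if it lifts along a certain power map, and the obstructions to such a lift are torsion. The use of divisibility to complete rows is due to Suslin \cite{Suslin77}; see also \cite{FRS}. The relative curve argument in Section~\ref{sec:rigidity} adapts the rigidity method of Suslin and Gabber \cite{Suslin83, Gabber}, in the framed form of Ananyevskiy and Druzhinin \cite{AD}, to a curve with a puncture. A rigidity theorem for logarithmic motives appears in \cite{Chen}.

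Two further consequences are given in Section~\ref{sec:applications}. In characteristic zero, the Chow groups of a henselian toric singularity are generated, with integer coefficients, by the closures of the strata. Also, meromorphic vector bundles on toroidal analytic spaces are locally free. The following cases are not settled by our method:

\subparagraph{Question}
Does Theorem~\ref{thm:main}~(i) hold when $0 < p < r$?

\subparagraph{Question}
Does it hold in mixed characteristic, or for singular $R$ that is not henselian?

\paragraph{Conventions}
Logarithmic schemes are fine, saturated, and locally noetherian. Projective modules are finitely generated.

A \emph{logarithmically regular local ring} is a noetherian local ring $(R, \m)$ together with a sharp, fine, and saturated monoid $P$ of rank $r$ and a homomorphism $\gamma \mapsto x^\gamma$ from $P$ to the multiplicative monoid of $R$. We require that the ideal $I$ generated by the $x^\gamma$ with $\gamma \neq 0$ lie in $\m$, that $R/I$ be regular, and that $\dim R = \dim R/I + r$. The strict henselizations of a logarithmically regular scheme are of this form. We write $X = \Spec R$ and fix a monomial $\pi = x^\gamma$ with $\gamma$ in the interior of $P$, so that $X^\circ = \Spec R[1/\pi]$. The ring $R$ is a normal domain and $X^\circ$ is regular \cite{Kato94}. We assume $r \geq 1$, since for $r = 0$ Theorem~\ref{thm:main} is trivial and Theorem~\ref{thm:gersten} is classical.

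The letter $k$ always denotes the prime field of $R$, which is perfect. We use the $\A^1$-homotopy theory of $k$ as in \cite{Morel}. Unless otherwise indicated, sheaves and their cohomology are taken in the Nisnevich topology. Cohomology theories commute with cofiltered limits of schemes along affine maps. We write $F_{-d}$ for the $d$-fold contraction of a strictly $\A^1$-invariant sheaf $F$. A \emph{homotopy module} $\M$ is an object of the heart of the homotopy $t$-structure on motivic spectra. It consists of strictly $\A^1$-invariant sheaves $\M_j$ with $(\M_j)_{-1} = \M_{j-1}$, and it represents the groups $H^i(-, \M_j)$. In the Grothendieck--Witt ring we have $(NN')_\epsilon = N_\epsilon N'_\epsilon$, and $N_\epsilon = N$ if $-1$ is a square.

\section{Standard local rings}

\paragraph{Definition}
A \emph{standard} ring is the henselization of $\kappa[P][y_1, \ldots, y_c]$ at the origin, where $\kappa$ is a finitely generated extension of $k$.

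\paragraph{}
The interior of a standard ring is a cofiltered limit of smooth affine $k$-schemes of bounded dimension, with \'etale transition maps.

\paragraph{Lemma} \label{lem:popescu}
A henselian, logarithmically regular local ring $R$ that contains $k$ is a filtered colimit of standard rings, along local homomorphisms of $k[P]$-algebras.

\begin{proof}
The completion $\hat R$ is isomorphic to $\kappa[[P]][[y_1, \ldots, y_c]]$, for some field $\kappa$ \cite[Theorem~(3.2)]{Kato94}. Since $k$ is perfect and $\kappa[P][y]$ is excellent, $k[P] \to \hat R$ is a regular homomorphism. Since $R \to \hat R$ is faithfully flat, $k[P] \to R$ is regular as well \cite[Tag 07NT]{stacks}. By Popescu's theorem \cite[Tag 07GC]{stacks}, $R$ is a filtered colimit of smooth $k[P]$-algebras $B$. It is therefore also the colimit of their henselizations $B_{\mathfrak q}^h$ at the preimages $\mathfrak q$ of $\m$.

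It remains to see that $B_{\mathfrak q}^h$ is standard. Let $\kappa'$ be its residue field. Choose elements $z_i \in B_{\mathfrak q}$ lifting a separating transcendence basis of $\kappa'$ over $k$, and elements $y_j$ lifting a regular system of parameters of $B_{\mathfrak q}/I$. Their differentials are a basis of $\Omega_{B/k[P]} \otimes \kappa'$, so $B_{\mathfrak q}$ is essentially \'etale over the local ring of $k(z)[P][y]$ at the origin. Thus $B_{\mathfrak q}^h$ and the henselization of $\kappa'[P][y]$ are finite \'etale local extensions of the same henselian ring. They have the same residue field, so they are isomorphic.
\end{proof}

\section{Modules of large rank}

\paragraph{Lemma} \label{lem:stably-free}
If $R$ is standard then every projective $R[1/\pi]$-module is stably free.

\begin{proof}
We use the Cox ring. The facets of $P$ give an embedding $P \to \mathbf N^s$ with $P = P^{\rm gp} \cap \mathbf N^s$. Let $\tilde R = R \otimes_{k[P]} k[t_1, \ldots, t_s]$. This is a regular noetherian ring of finite dimension, because $k[P] \to R$ is a regular homomorphism. It is graded by $\mathbf Z^s / P^{\rm gp}$, and its part of degree zero is $R$. Every homogeneous element outside the maximal ideal $(\m, t_1, \ldots, t_s)$ is a unit. By the graded Nakayama lemma, every finitely generated graded projective module is graded free. Hence every finitely generated graded $\tilde R$-module has a finite graded free resolution.

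Inverting $\pi$ inverts all of the $t_i$, so each graded piece of $\tilde R[1/\pi]$ is free of rank one over $R[1/\pi]$. Write a given projective module as $\mathcal E_0[1/\pi]$, with $\mathcal E_0$ finite over $R$. Resolve $\mathcal E_0 \otimes_R \tilde R$, invert $\pi$, and take the part of degree zero. The result is a finite free resolution of $\mathcal E_0[1/\pi]$, and a projective module with such a resolution is stably free.
\end{proof}

The next argument follows the regular case \cite{BR, Rao}.

\paragraph{Lemma} \label{lem:large-rank}
If $R$ is standard then every projective $R[1/\pi]$-module $\mathcal E$ of rank at least $r$ is free.

\begin{proof}
The local ring $R_I$ has dimension $r$, so $R_I[1/\pi]$ has dimension at most $r - 1$. By Lemma~\ref{lem:stably-free} and the cancellation theorem of Bass, $\mathcal E$ is free over $R_I[1/\pi]$. Thus $\mathcal E[1/f]$ is free for some $f \in R \setminus I$. We may assume that $f$ is not a unit, so $c \geq 1$. After a substitution $y_j \mapsto y_j + y_c^{e_j}$ for $j < c$, we may also assume that $f \notin (I, y_1, \ldots, y_{c-1})$.

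Let $R'$ be the henselization of $\kappa[P][y_1, \ldots, y_{c-1}]$. By henselian Weierstrass preparation, $f$ is a unit times a monic polynomial $g \in R'[y_c]$, and $R'[y_c]/(g) \to R/(g)$ is an isomorphism. Since $R$ is flat over $R'[y_c]$, we can glue $\mathcal E$ to a free module over $R'[y_c][1/\pi g]$ \cite[Tag 05ES]{stacks}. This gives a projective module $\mathcal E'$ over $R'[1/\pi][y_c]$ that pulls back to $\mathcal E$. A projective module over a polynomial ring in one variable is free if it becomes free after inverting a monic polynomial \cite[Theorem~3]{Quillen}. Therefore $\mathcal E'$ is free, and so is $\mathcal E$.
\end{proof}

\section{Rigidity on a punctured line} \label{sec:rigidity}

\paragraph{} \label{par:transfer}
We recall the framed transfers of a motivic spectrum $\E$ \cite{DJK, EHKSY}. Let $S$ be an essentially smooth $k$-scheme and let $C \to \A^1_S$ be a separated \'etale morphism of finite type. Write $\lambda$ for the coordinate on $\A^1$. Let $g$ be a function on $C$, and let $Z$ be an open and closed subset of its zero locus that is finite over $S$.

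Pulling back the Thom class of $\A^1/\Gm$ along $g$ gives a class $\operatorname{th}(g)$ in the stable cohomotopy of $C$ with supports in $Z$. Because $Z$ is proper over $S$ and $d\lambda$ trivializes $\Omega_{C/S}$, there is a Gysin map $\E_Z^{i+2,j+1}(C) \to \E^{i,j}(S)$. For $\alpha \in \E^{i,j}(C)$, let $\tr_{Z,g}(\alpha)$ be the image of $\operatorname{th}(g) \cup \alpha$. It has the following properties:
\begin{enumerate}[label=(\alph{*})]
\item \label{item:additive} It depends only on a neighborhood of $Z$, it is additive for disjoint unions in $Z$, and it commutes with base change in $S$.
\item \label{item:section} If $Z$ is the image of a section $s$ and $g = \lambda - s^\ast\lambda$ then $\tr_{Z,g}(\alpha) = s^\ast \alpha$.
\item \label{item:power} If $g = u h^N$ near $Z$, with $u$ a unit, then $\tr_{Z,g}(\alpha) = \tr_{Z,h}(\langle u \rangle N_\epsilon \alpha)$.
\end{enumerate}
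The last property holds because the endomorphism $z \mapsto u z^N$ of $\A^1/\Gm$ has stable class $\langle u \rangle N_\epsilon$. We omit $Z$ from the notation when it is the whole zero locus.

\paragraph{} \label{par:curve}
In the rest of this section, $R$ is standard and $o$ is the closed point of $X$. We fix an affine \'etale morphism $C \to \A^1_X$ that is an isomorphism over $\A^1_o$. For each $a \in R$, Hensel's lemma gives a unique section $s_a : X \to C$ on which $\lambda = a$. We also write $s_a$ for its image, a Cartier divisor. Let $C^\circ \subset C$ be the locus where $\lambda \pi$ is invertible.

To \emph{shrink} $C$ will mean to replace it with an affine open neighborhood of $C_o$. These are cofinal among all neighborhoods of $C_o$, and they contain all of the $s_a$.

\paragraph{Lemma} \label{lem:compactify}
After shrinking $C$, there is an open immersion of $C$ into a projective $X$-scheme $\bar C$ such that $\cO_{\bar C}(s_0)$ is ample and the inclusion $\A^1_o = C_o \subset \bar C_o$ extends to a universal homeomorphism $\nu : \bP^1_o \to \bar C_o$.

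\begin{proof}
By Zariski's main theorem, $C$ is open in a finite $\bP^1_X$-scheme $D$. Replace $D$ with its connected component that contains $C_o$, and shrink $C$ accordingly. Since $R$ is henselian, $D_o$ is connected.

The maps $H^1(D, \cO((m-1)s_0)) \to H^1(D, \cO(ms_0))$ are surjections of finite $R$-modules, so they are bijective for large $m$. For such an $m$ there is a section $g$ of $\cO(ms_0)$ that does not vanish anywhere on $s_0$. It defines a morphism $g : D \to \bP^1_X$ whose polar divisor is $ms_0$. Let $D \to \bar C \to \bP^1_X$ be the Stein factorization.

The function $g$ is not constant on $C_o$, which is open in $D_o$. Thus every point of $C_o$ is isolated in its fiber of $g$, and $D \to \bar C$ is an isomorphism over a neighborhood of the image of $C_o$ \cite[Proposition~(4.4.1)]{ega3}. We shrink $C$ so that it is open in $\bar C$. The divisor $ms_0$ is the preimage of $\infty$ under the finite map $\bar C \to \bP^1_X$, so it is ample.

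The irreducible components of $D_o$ other than the closure of $C_o$ do not meet $s_0$, so they are contracted to points. Since $\bar C_o$ is connected, it is the closure of $C_o$. Hence the extension $\nu : \bP^1_o \to \bar C_o$ is finite and surjective. It is an isomorphism over $C_o$ and sends the rational point $\infty$ outside $C_o$. It is therefore a universal homeomorphism.
\end{proof}

\paragraph{}
It follows that $\bar C \setminus C$ is proper over $X$ with a single point, $\nu(\infty)$, in its closed fiber. It is therefore finite over $X$, and it is the spectrum of a henselian local ring. This remains true after any further shrinking of $C$.

\paragraph{Proposition} \label{prop:rigidity}
Let $N$ be invertible in $k$, and suppose that $N_\epsilon$ annihilates $\E$. Let $b$ be a positive power of $\pi$ and put $a = b^N$. Then for each $\alpha \in \E^{\ast,\ast}(C^\circ)$ there is a unit $u$ on $X^\circ$ such that
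\begin{equation*}
s_1^\ast \alpha = \langle u \rangle \, s_a^\ast \alpha \qquad \text{in } \E^{\ast,\ast}(X^\circ).
\end{equation*}

\begin{proof}
Choose $\bar C$ as in Lemma~\ref{lem:compactify}. We first extract an $N$-th root of $\cO(s_1 - s_a)$. The pullback of this line bundle along $\nu$ is trivial, generated by $\lambda/(\lambda - 1)$. By proper base change and the topological invariance of \'etale cohomology,
\begin{equation*}
H^2_{\text{\'et}}(\bar C, \mu_N) \simeq H^2_{\text{\'et}}(\bP^1_o, \mu_N).
\end{equation*}
The Kummer sequence therefore gives a line bundle $\mathcal N$ on $\bar C$ and an isomorphism $\mathcal N^N \simeq \cO(s_1 - s_a)$. The bundle $\nu^\ast \mathcal N$ has degree zero, so it has a generator $e$. Scaling the isomorphism by a constant, we arrange that $e^N = \lambda/(\lambda-1)$.

Shrink $C$ so that $\mathcal N$ is trivial on $C$, which is possible because $C$ is affine and $\mathcal N$ is trivial on $C_o$. Shrink it further so that the zero loci of $\lambda$, $\lambda - 1$, and $\lambda - a$ are exactly $s_0$, $s_1$, and $s_a$. Put
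\begin{equation*}
W = (\bar C \setminus C)_{\rm red} \amalg s_0, \qquad W^\circ = W \mathop\times_X X^\circ .
\end{equation*}
Then $C^\circ$ is the complement of $W^\circ$ in $\bar C \mathop\times_X X^\circ$. Over $X^\circ$, the sections $s_1$ and $s_a$ are disjoint from $W$, so the rational function $1$ generates $\cO(s_1 - s_a)$ along $W^\circ$.

We claim that $\mathcal N$ has a generator $\theta$ on $W^\circ$ with $\theta^N = 1$. On $\bar C \setminus C$, the function $1$ generates $\mathcal N^N$ and has the value $e(\infty)^N$ at the closed point. It has an $N$-th root by Hensel's lemma. Near $s_0$, the function $(\lambda - a)/(\lambda - 1)$ generates $\mathcal N^N$ and has the value $e(0)^N$ at the closed point. Its restriction to $s_0$ is therefore $e_0^N$ for a generator $e_0$ of $\mathcal N$ on $s_0$. Over $X^\circ$ this restriction is $a \cdot 1 = b^N \cdot 1$, so $e_0/b$ is the required root. This proves the claim.

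Every line bundle on $\bar C$ is trivial on $W$, on $s_1$, and on $s_a$, since these schemes are semilocal. From now on we work over $X^\circ$. Let $\mathcal L = \cO(ms_0)$ with $m$ large. By Serre's vanishing theorem, there is a section $h_0$ of $\mathcal L$ that generates it along $W^\circ \amalg s_1$. Likewise there is a section $h_1$ of $\mathcal L \otimes \mathcal N$ that generates it along $s_a$ and equals $h_0 \theta$ on $W^\circ$. Let $\sigma_1$ and $\sigma_a$ be the canonical sections of $\cO(s_1)$ and $\cO(s_a)$. Then
\begin{equation*}
g_0 = \sigma_1 h_0^N \qquad \text{and} \qquad g_1 = \sigma_a h_1^N
\end{equation*}
are sections of the same line bundle $\mathcal L^N(s_1)$. They agree on $W^\circ$ and do not vanish anywhere on it. The zero locus of $g_t = (1-t) g_0 + t g_1$ is thus proper over $X^\circ \times \A^1$ and contained in the affine scheme $C^\circ \times \A^1$. Hence it is finite over $X^\circ \times \A^1$.

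All of the line bundles above are trivial on $C^\circ$. After choosing trivializations, we may regard $g_t$, $h_0$, and $h_1$ as functions, with
\begin{equation*}
g_0 = u_0 (\lambda - 1) h_0^N, \qquad g_1 = u_1 (\lambda - a) h_1^N
\end{equation*}
for units $u_0$ and $u_1$. By \ref{par:transfer}~\ref{item:additive} and homotopy invariance, $\tr_{g_0}(\alpha) = \tr_{g_1}(\alpha)$.

The zero locus of $g_0$ is the disjoint union of $s_1$ and the zero locus of $h_0$. By \ref{item:power}, the second part contributes nothing to $\tr_{g_0}(\alpha)$. By \ref{item:section} and \ref{item:power}, the first contributes $\langle v_0 \rangle s_1^\ast \alpha$ for a unit $v_0$ on $X^\circ$. In the same way, $\tr_{g_1}(\alpha) = \langle v_1 \rangle s_a^\ast \alpha$ for a unit $v_1$. We take $u = v_1/v_0$.
\end{proof}

\section{Cohomology of the interior}

\paragraph{} \label{par:gersten}
We now prove Theorem~\ref{thm:gersten}. The idea is that the torus action, evaluated at a high power of $\pi$, moves $X^\circ$ off any given hypersurface.

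\begin{proof}
A class in the kernel vanishes after inverting a single nonzero element of $R$. By Lemma~\ref{lem:popescu}, we may therefore assume that $R$ is standard. Put $Q = P \oplus \mathbf N^c$ and $A = \Spec \kappa[Q]$. The class comes from some $\alpha \in \E^{\ast,\ast}(V^\circ)$, where $V \to A$ is a connected affine \'etale neighborhood of the origin and $V^\circ$ is the locus $\pi \neq 0$. We may assume that the fiber of $V$ over the origin is a single rational point. We may also assume that $\alpha$ vanishes on $V^\circ[1/f]$ for a nonzero function $f$ on $V$.

Expand $f$ as an element of $\hat R = \kappa[[Q]]$. There is a homomorphism $w : Q \to \mathbf N$, positive on $Q \setminus \{0\}$, that attains its minimum $w_0$ on the support of $f$ at exactly one exponent $(\gamma, \beta) \in P \oplus \mathbf N^c$. Indeed, a finite subset of the support generates the same ideal of $Q$ as the whole support, and any positive $w$ that is injective on this subset will do. Let $w_j$ be the weight of $y_j$. Define $H : \A^1_X \to A$ by
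\begin{equation*}
H^\ast x^\delta = \lambda^{w(\delta)} x^\delta \quad (\delta \in P), \qquad H^\ast y_j = \lambda^{w_j} \bigl( \lambda y_j + (1 - \lambda) \pi \bigr).
\end{equation*}
This morphism sends $\A^1_o$ to the origin, so $C = \A^1_X \mathop\times_A V$ is as in \ref{par:curve}. The projection $q : C \to V$ carries $C^\circ$ into $V^\circ$, and $q s_1$ is the canonical map $X \to V$.

Let $a = \pi^{mN}$, with $m$ so large that $a \in x^\gamma \pi^{|\beta|} \m$. Put $\psi = q s_a$. Since $a y_j + (1-a)\pi$ is $\pi$ times a unit, $\psi^\ast$ takes the term of $f$ with exponent $(\gamma, \beta)$ to a unit times $a^{w_0} x^\gamma \pi^{|\beta|}$. It takes the sum of the other terms into $a^{w_0 + 1} \hat R$. Therefore $\psi^\ast f$ is a unit times the monomial $a^{w_0} x^\gamma \pi^{|\beta|}$. This holds in $\hat R$, and hence in $R$ by faithful flatness.

It follows that $\psi$ maps $X^\circ$ into $V^\circ[1/f]$, so $s_a^\ast q^\ast \alpha = 0$. By Proposition~\ref{prop:rigidity}, $s_1^\ast q^\ast \alpha = 0$. This is the class with which we began.
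\end{proof}

\paragraph{Corollary} \label{cor:homotopy-module}
Suppose that $R$ is standard, that $N$ is invertible in $k$, and that $\M$ is a homotopy module annihilated by $N_\epsilon$. Then $H^i(X^\circ, \M_j) = 0$ for all $i > 0$ and all $j$.

\begin{proof}
A field has no higher Nisnevich cohomology, so this follows from Theorem~\ref{thm:gersten}.
\end{proof}

\paragraph{} \label{par:bachmann}
Unstable homotopy sheaves are not given to us as homotopy modules. We bridge the gap with the following theorem of Bachmann \cite[Section~4]{Bachmann}, which proves \cite[Conjecture~6.10]{BY} in weights at least $3$:

\begin{quote}
If $F$ is a strictly $\A^1$-invariant sheaf over a perfect field, there is a homotopy module $\M$ and a morphism $\M_0 \to F$ that induces an isomorphism $\M_{-3} \to F_{-3}$.
\end{quote}

In the notation of those papers, the theorem says that $\omega^\infty$ is an equivalence from the heart of $3$-effective $\bP^1$-spectra to the heart of $3$-effective $S^1$-spectra. The $3$-effective cover $f_3 F$ lies in the latter heart, and $\M_0 = \pi_0(f_3 F)$. The map $f_3 F \to F$ is an equivalence on threefold $\Gm$-loops, which gives the statement about contractions.

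\paragraph{Proposition} \label{prop:torsion}
Suppose that $R$ is standard. Let $N$ be invertible in $k$, and assume that $N$ is even unless $k$ has characteristic $2$. Let $F$ be a strictly $\A^1$-invariant sheaf such that $F(L)[1/N] = 0$ for every finitely generated field $L$ over $k$ in which $-1$ is a square. Then $H^i(X^\circ, F) = 0$ for $i \geq 3$.

\begin{proof}
Choose $\M$ as in \ref{par:bachmann}, and let $\M' \subset \M$ be the increasing union of the kernels of $(N^m)_\epsilon$ for $m \geq 1$. By Corollary~\ref{cor:homotopy-module}, $H^i(X^\circ, \M'_0) = 0$ for $i > 0$.

We claim that $\M'_{-3} = \M_{-3}$. This can be checked on sections over a finitely generated field $L$. Let $s$ be an element of
\begin{equation*}
\M_{-3}(L) = F_{-3}(L) \subset F(L(t_1,t_2,t_3)).
\end{equation*}
If $-1$ is a square in $L$ then $s$ is killed by some $N^m = (N^m)_\epsilon$. Otherwise $N$ is even, and some $N^m s$ vanishes over $L(\sqrt{-1})$. The trace form of this extension is $\langle 2, -2 \rangle = 2_\epsilon$, so the transfer gives $2_\epsilon N^m s = 0$. As $(N^{m+1})_\epsilon = \frac{N}{2} \cdot N^m 2_\epsilon$, the claim follows.

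Contraction is exact, so the kernel and the cokernel of $\M'_0 \to F$ have vanishing third contractions. The term of degree $i$ in the Rost--Schmid complex of a sheaf is built from its $i$-th contraction \cite[Corollary~5.43]{Morel}. Hence the kernel and the cokernel have no cohomology in degrees $\geq 3$. It follows that $H^i(X^\circ, \M'_0) \to H^i(X^\circ, F)$ is surjective for $i \geq 3$.
\end{proof}

\section{Unimodular rows}

\paragraph{}
Fix $n \geq 2$, and let $N$ be the largest divisor of $n!$ that is invertible in $k$. Then $N$ is even unless $k$ has characteristic $2$. Write $S = \A^{n+1} \setminus \{0\}$ and consider
\begin{equation*}
\phi : S \to S, \qquad (z_0, z_1, \ldots, z_n) \mapsto (z_0^N, z_1, \ldots, z_n).
\end{equation*}
Let $\Phi$ be the $\A^1$-homotopy fiber of $\phi$. Below, $\pi_i$ denotes the $i$-th $\A^1$-homotopy sheaf.

\paragraph{Lemma} \label{lem:fiber}
The space $\Phi$ is $\A^1$-connected. The sheaf $\pi_1 \Phi$ is zero if $n \geq 3$, and is $\mathbf K_3^{\rm MW}/N_\epsilon$ if $n = 2$. Every $\pi_i \Phi$ satisfies the hypothesis of Proposition~\ref{prop:torsion}.

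\begin{proof}
The space $S$ is $\A^1$-equivalent to $S^n \wedge \Gm^{\wedge (n+1)}$. By \cite[Theorem~6.40 and Corollary~6.43]{Morel}, it is $(n-1)$-connected, $\pi_n S = \mathbf K^{\rm MW}_{n+1}$, and its pointed self-maps are classified by their degrees in the Grothendieck--Witt ring. The degree of $\phi$ is $N_\epsilon$ \cite[Lemma~3.14]{Morel}. The first two assertions follow from the long exact sequence of homotopy sheaves.

For the last assertion we extend the base field to $k(\sqrt{-1})$, an operation that commutes with forming homotopy sheaves. Then $N_\epsilon = N$, so $\phi$ is homotopic to the map induced by a map of degree $N$ on the simplicial sphere $S^n$. It is therefore an equivalence after localization at $\mathbf Z[1/N]$. For an $\A^1$-simply connected space, this localization has the effect of tensoring the homotopy sheaves with $\mathbf Z[1/N]$ \cite[Section~4.3]{AFH}. Thus $\phi$ induces an isomorphism on each $(\pi_i S)[1/N]$, and $(\pi_i \Phi)[1/N] = 0$.
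\end{proof}

\paragraph{Proposition} \label{prop:lift}
Suppose that $R$ is standard. Every morphism $X^\circ \to S$ factors as $X^\circ \to V \xrightarrow{a} S$, where $V$ is a smooth affine $k$-scheme and $a$ lifts along $\phi$ in the $\A^1$-homotopy category.

\begin{proof}
Write $X^\circ$ as a cofiltered limit of smooth affine $k$-schemes $V$ of dimension at most $d$. The morphism is defined on one of them. Since the source and target of $\phi$ are $\A^1$-simply connected, its Moore--Postnikov tower consists of principal fibrations \cite[Section~4.2]{AFH}. The successive obstructions to a lift lie in the groups
\begin{equation*}
H^{i+1}(V, \pi_i \Phi), \qquad 1 \leq i < d .
\end{equation*}
The colimit of such a group over all $V$ is $H^{i+1}(X^\circ, \pi_i \Phi)$. For $i = 1$ it vanishes by Lemma~\ref{lem:fiber} and Corollary~\ref{cor:homotopy-module}, applied to the homotopy module $\mathbf K^{\rm MW}_\ast/N_\epsilon$. For $i \geq 2$ it vanishes by Lemma~\ref{lem:fiber} and Proposition~\ref{prop:torsion}. Each obstruction can therefore be killed by passing further along the system, and after finitely many steps we obtain the lift.
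\end{proof}

\paragraph{} \label{par:main}
We can now prove Theorem~\ref{thm:main}. We use two more results. Suslin's theorem says that if $(z_0, \ldots, z_n)$ is a unimodular row over a commutative ring and $n!$ divides $m_0 \cdots m_n$, then the row $(z_0^{m_0}, \ldots, z_n^{m_n})$ has free kernel \cite[Theorem~2]{Suslin77}. Affine representability says that vector bundles of rank $n$ on a smooth affine $k$-scheme are classified by $\A^1$-homotopy classes of maps to $\mathrm B\GL_n$ \cite[Theorem~1]{AHW}.

\begin{proof}
By Lemma~\ref{lem:popescu}, we may assume that $R$ is standard. We use descending induction on the rank $n$ of $\mathcal E$. The case $n \geq r$ is Lemma~\ref{lem:large-rank}. The case $n \leq 1$ follows from Lemma~\ref{lem:stably-free} by taking determinants.

Suppose that $2 \leq n < r$. By induction, $\mathcal E \oplus \cO$ is trivial; in case (ii) this holds after replacing $\mathcal E$ with a Frobenius pullback. Thus $\mathcal E$ is the kernel of a unimodular row. In other words, it is pulled back along a morphism $X^\circ \to S$ from the kernel $\mathcal K$ of the tautological row on $S$. Let $\xi : S \to \mathrm B\GL_n$ classify $\mathcal K$, and choose $a : V \to S$ as in Proposition~\ref{prop:lift}.

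If $p > 0$, write $n! = p^e N$ and let $\Fr^e$ be the $e$-th power of the absolute Frobenius, which is a morphism over $k$. If $p = 0$, let $\Fr^e$ be the identity. In case (i), $\Fr^e$ is always the identity, because $n < r$. By Suslin's theorem, $(\Fr^e \circ \phi)^\ast \mathcal K$ is trivial on the affine quadric $\sum z_i z'_i = 1$. The projection from this quadric to $S$ is an $\A^1$-equivalence, so $\xi \circ \Fr^e \circ \phi$ is null-homotopic.

Since $a$ lifts along $\phi$, the map $\xi \circ \Fr^e \circ\, a = \xi \circ a \circ \Fr^e$ is null-homotopic as well. By affine representability, $(\Fr^e)^\ast a^\ast \mathcal K$ is trivial on $V$. Its pullback to $X^\circ$ is $(\Fr^e)^\ast \mathcal E$.
\end{proof}

\section{Examples and counterexamples}

\paragraph{Example}
Let $R$ be the completed local ring at the vertex of the variety of complex $\ell \times m$ matrices of rank at most one, where $\ell, m \geq 2$. With its toric logarithmic structure it has $r = \ell + m - 1$, and its interior is obtained by inverting all of the entries. By Theorem~\ref{thm:main}, every vector bundle on the interior is trivial. The class group of $R$ is $\mathbf Z$, so this is not a quotient singularity and cannot be resolved by a root stack. The whole interior also cannot be enlarged at will: the punctured spectrum of $R$ is regular, but it carries nontrivial line bundles.

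\paragraph{Example}
Logarithmic regularity is needed even when $R$ is regular and the bundle is stably free. Let $R$ be the henselization of $\mathbf C[x_1, x_2, x_3, y_1, y_2, y_3]$ at the origin, and let $f = \sum x_i y_i$. The row $(x_1, x_2, x_3)$ is unimodular over $R[1/f]$. Elements of $R[1/f]$ restrict to continuous functions on a small sphere $S^5$ in the real subspace $y = \bar x$. A basis of the kernel of the row would therefore trivialize the principal bundle $\mathrm{SU}(3) \to S^5$. That bundle is not trivial, so the kernel is not free.

\section{Logarithmic \'etale descent}

\paragraph{Proposition} \label{prop:interior}
Let $X$ be a logarithmic scheme as in Theorem~\ref{thm:descent}. Restriction to $X^\circ$ is an equivalence from the groupoid of logarithmic vector bundles of rank $n$ on $X$ to the groupoid of vector bundles of rank $n$ on $X^\circ$.

\begin{proof}
On the strict \'etale site of $X$ we have $\logGL = j_\ast \GL_n$. The restriction functor is therefore fully faithful. Its essential image consists of the bundles that become trivial on the interiors of an \'etale cover of $X$.

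Let $\mathcal E$ be any bundle of rank $n$ on $X^\circ$. By Theorem~\ref{thm:main}, it is trivial on the interior of each strict henselization of $X$. Since $j$ is affine and $\mathcal E$ is of finite presentation, each of these trivializations is defined on the interior of an \'etale neighborhood. Thus $\mathcal E$ lies in the essential image.
\end{proof}

\paragraph{}
We deduce Theorem~\ref{thm:descent}. The proof applies to every jointly surjective family of logarithmically \'etale morphisms, so it is not affected by the distinctions among logarithmic \'etale topologies drawn in \cite{HS}.

\begin{proof}
Let $\{ Y_i \to X \}$ be such a family. The $Y_i$ and their fine and saturated fiber products over $X$ are logarithmically regular \cite[Theorem~(8.2)]{Kato94}. A logarithmically \'etale morphism does not increase the rank of the characteristic monoid. Hence all of these schemes satisfy the hypothesis of the theorem, and their interiors are the preimages of $X^\circ$.

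It follows that $\{ Y_i^\circ \to X^\circ \}$ is an \'etale cover, and that passing to interiors commutes with the fiber products. By Proposition~\ref{prop:interior}, descent data for logarithmic vector bundles along $\{ Y_i \to X \}$ are equivalent to descent data for vector bundles along $\{ Y_i^\circ \to X^\circ \}$. These are equivalent to vector bundles on $X^\circ$, and therefore to logarithmic vector bundles on $X$.
\end{proof}

\section{Cycles and meromorphic bundles} \label{sec:applications}

\paragraph{Corollary} \label{cor:chow}
Let $X$ be the spectrum of a henselian, logarithmically regular local ring that contains a field. If $i \geq 1$ and $(i-1)!$ is invertible on $X$ then $\CH^i(X^\circ) = 0$. In characteristic zero, the Chow groups of $X$ are generated by the closures of the logarithmic strata.

\begin{proof}
For a regular scheme over a field, $\CH^i$ is the $i$-th Zariski cohomology group of the $K$-theory sheaf $\mathcal K_i$ \cite{Panin}. This proves the corollary when $r = 0$. By Lemma~\ref{lem:popescu}, it also reduces the first assertion to the case of a standard ring.

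Put $N = (i-1)!$. If $Z \subset X^\circ$ is integral of codimension $i$ then $c_i(\cO_Z) = \pm N [Z]$ \cite[Example~15.3.6]{Fulton}. Since $K_0(X^\circ) = \mathbf Z$ by Lemma~\ref{lem:stably-free}, the group $\CH^i(X^\circ)$ is killed by $N$. On the other hand, $N_\epsilon$ acts on Milnor $K$-theory as $N$, so
\begin{equation*}
\CH^i(X^\circ)/N = H^i(X^\circ, \mathbf K_i^{\rm M}/N) = 0
\end{equation*}
by Corollary~\ref{cor:homotopy-module}. This proves the first assertion.

Each stratum of $X$ is the interior of its closure, which is again henselian and logarithmically regular \cite[Proposition~(7.2)]{Kato94}. The second assertion follows by induction from the localization sequence.
\end{proof}

\paragraph{Corollary} \label{cor:analytic}
Let $X$ be a complex analytic space with a toroidal boundary $D$. A finitely presented $\cO_X(\ast D)$-module that is locally free away from $D$ is locally free over $\cO_X(\ast D)$.

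\begin{proof}
The local ring $R$ at a point $x$ of $D$ is henselian and logarithmically regular. Near $x$, write the module as $\mathcal E[1/\pi]$ with $\mathcal E$ coherent, and let $n$ be its rank away from $D$. The $(n-1)$-st Fitting ideal of $\mathcal E_x$ is zero, and by the Nullstellensatz the $n$-th contains a power of $\pi$. Thus $\mathcal E_x[1/\pi]$ is projective over $R[1/\pi]$, and it is free by Theorem~\ref{thm:main}.

After clearing denominators, a basis gives a map $\cO_X^n \to \mathcal E$ near $x$. Its kernel and cokernel are killed by a power of $\pi$ at $x$, and hence in a neighborhood of $x$. On that neighborhood the map becomes an isomorphism when $\pi$ is inverted.
\end{proof}

\end{document}
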